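\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\title{Wave invariants at isolated closed geodesics, and silent lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

This article gives a closed formula for the wave invariants of a closed geodesic $\gamma$ of a smooth closed Riemannian manifold $(M,g)$, with no condition on the Floquet exponents. The formula is then used to construct metrics whose wave trace is smooth at the length of a closed geodesic.

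Let $\dim M=n+1\ge2$ and $U(t)=e^{it\sqrt\Delta}$. Closed geodesics are oriented and may be iterated. We write $L=mL^\#$ for the length of $\gamma$, where $L^\#$ is the primitive length, and $\sigma$ for its Morse index. The Poincar\'e map $P_\gamma$ acts on normal Jacobi fields by $P_\gamma Y(s)=Y(s+L)$, and $\gamma$ is {\it non-degenerate} if $\det(I-P_\gamma)\ne0$. If all closed geodesics of length $L$ are non-degenerate, then by [DG] the distribution $\Tr U(t)$ is near $t=L$, modulo $C^\infty$, the sum of their contributions
\begin{equation}\label{exp}
\begin{gathered}
e_\gamma(t)\sim a_{\gamma,-1}(t-L+i0)^{-1}+\sum_{k\ge0}a_{\gamma k}(t-L+i0)^k\log(t-L+i0),\\
a_{\gamma,-1}=\frac{i^{\sigma+1}L^\#}{2\pi|\det(I-P_\gamma)|^{1/2}} .
\end{gathered}
\end{equation}

Our formula has three ingredients. The first is the Green's kernel $G(s,s')$ of the Jacobi operator $-\frac{D^2}{ds^2}-K(s)$, $K=R(\cdot,\dot\gamma)\dot\gamma$, on $L$-periodic normal fields. It is quadratic in the Jacobi fields and of degree one in the {\it Floquet matrix} $\beta=(I-P_\gamma)^{-1}$.

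The second is Wick's rule. For a monomial in the components of formal normal vectors $x(s_i),\dot x(s_i)$, let $\la\cdot\ra$ be the sum, over all ways of grouping the factors in pairs, of the product of the values
\[
\la\partial^ax(s)\otimes\partial^bx(s')\ra=\partial_s^a\partial_{s'}^bG(s,s'),\qquad a,b\in\{0,1\}.
\]
The derivatives are taken off the diagonal. At $s=s'$ we use the mean of the two one-sided limits.

The third is a sequence of polynomials $V_j(s)$ of degree $\le j+2$ in $x(s),\dot x(s)$. Their coefficients are polynomials in the derivatives $\partial^\mu g$ of the metric in Fermi coordinates, and they are given by the algebraic recursion (\ref{ric}). Put $z_0=1$ and
\begin{equation}\label{zp}
z_p=\sum_{r=1}^p(-1)^r\sum_{\substack{j_1+\dots+j_r=p\\ j_i\ge1}}\ \int_{0<s_1<\dots<s_r<L}\la V_{j_1}(s_1)\cdots V_{j_r}(s_r)\ra\,ds .
\end{equation}

\begin{thmA}
For every non-degenerate closed geodesic and every $k\ge0$,
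\[
a_{\gamma k}=\frac{a_{\gamma,-1}}{k!}\Big(z_{2k+2}+\frac kL\,z_{2k}\Big).
\]
Hence $a_{\gamma k}/a_{\gamma,-1}$ is real. It is a sum of iterated integrals of universal polynomials in $L^{-1}$, the $\partial^\mu g$, the Jacobi fields with their first derivatives, and the entries of $\beta$, where:

\noindent (i) $|\mu|\le 2k+4$;

\noindent (ii) the degree in the Jacobi fields is at most $6k+6$;

\noindent (iii) there are at most $2k+2$ integrations, of which $2k+1$ are indefinite;

\noindent (iv) the degree in $\beta$ is at most $3k+3$.

\noindent All four bounds are optimal. No formula of this kind obeys a smaller one, even for elliptic geodesics on surfaces whose Floquet exponent is an irrational multiple of $\pi$.
\end{thmA}

On a surface with Gauss curvature $K$, in Fermi coordinates $(s,y)$, the case $k=0$ reads
\begin{multline}\label{dim2}
\frac{a_{\gamma0}}{a_{\gamma,-1}}=\frac18\int_0^L\Big[K+\big(K_{yy}+\tfrac14K_{ss}\big)G(s,s)^2\Big]ds\\
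+\frac1{24}\int_0^L\!\!\int_0^LK_y(s)K_y(s')\Big[3G(s,s)G(s,s')G(s',s')+2G(s,s')^3\Big]ds\,ds'.
\end{multline}

Theorem A strengthens Zelditch's structure theorem. That theorem was proved in [Z.1, Theorem A] for elliptic $\gamma$ whose Floquet exponents, together with $\pi$, are rationally independent. It was extended in [Z.2, Theorem I] to other $\gamma$ whose Poincar\'e map has simple eigenvalues without multiplicative resonances. Like the work of Guillemin [G], these papers pass through the quantum Birkhoff normal form, and they give an algorithm for the coefficients. Theorem A evaluates the coefficients, allows resonances and Jordan blocks, and shows that the small denominators of the normal form cancel.

The bounds (i)--(iii) are those of [Z.1,2]. In place of (iv), those papers state the bound $k+2$. This holds for the terms of (\ref{zp}) with $r=1$, but \S4.2 shows that it fails for the whole invariant.

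The formula extends to degenerate geodesics, where (\ref{exp}) is no longer available. Call $\gamma$ {\it isolated} if no other closed geodesic of length near $L$ passes near it in $S^*M$. Then $e_\gamma(t)=\Tr\Psi U(t)$ near $t=L$, where $\Psi$ is a self-adjoint microlocal cutoff to $\gamma$. Let $\rho$ be a real cutoff to a small neighborhood of $L$, equal to $1$ near $L$, and put
\[
w(\lambda)=\Tr\,\Psi\int\rho(t)e^{it(\lambda-\sqrt\Delta)}dt .
\]
This is the complex conjugate of the Fourier transform of $\rho e_\gamma$.

Let $\nu_1,\dots,\nu_d$ be an $L^2$-orthonormal basis of the space $\N$ of $L$-periodic normal Jacobi fields. Let $G$ now invert the Jacobi operator on $\N^\perp$ and vanish on $\N$. For $v\in\R^d$, define $\la\cdot\ra_v$ by replacing $x(s)$ with $x(s)+\sum v_a\nu_a(s)$ before applying Wick's rule. Define $z_p(v)$ by (\ref{zp}) with $\la\cdot\ra_v$ in place of $\la\cdot\ra$.

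\begin{thmB}
Let $\gamma$ be any isolated closed geodesic. Then, as $\lambda\to+\infty$,
\[
w(\lambda)=\frac{c_\gamma}{im}\frac{d}{d\lambda}\Big[\lambda^{d/2}e^{i\lambda L}\int_{\R^d}e^{i\lambda S(u)}A(u,\lambda)\,du\Big]+O(\lambda^{-\infty}).
\]
Here $c_\gamma\neq0$ is a constant, $S=O(|u|^3)$ is smooth and real, and $A\sim\sum_lA_l(u)(i/\lambda)^l$ is supported near $u=0$, with $A_0(0)=1$. The Taylor series of $S$ and of all the $A_l$ at $0$ are given by the identity of formal series
\begin{equation}\label{gen}
e^{-S(\ep v)/\ep^2}\sum_{l\ge0}\ep^{2l}A_l(\ep v)=\sum_{p\ge0}\ep^pz_p(v).
\end{equation}
\end{thmB}

In the logarithm of (\ref{gen}), the monomials $\ep^pv^\mu$ with $|\mu|=p+2$ come from $S$ and those with $|\mu|\le p$ come from $A$. So the identity does determine both.

Apart from a refocusing case, which on a surface is the case $P_\gamma=-I$, reality is the only constraint on the invariants in Theorem A.

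\begin{thmC}
Let $\gamma$ be non-degenerate. Suppose that, for some $s$, some normal Jacobi field vanishes at $s$ but not at $s+L$. Let $c_0,c_1,\dots$ be any real numbers. Then there is $\phi\in C^\infty(M)$, vanishing to fourth order along $\gamma$, such that the metric $e^{2\phi}g$ has $a_{\gamma k}=c_ka_{\gamma,-1}$ for all $k\ge0$. One can take $\phi$ arbitrarily small in $C^3$ and supported arbitrarily close to $\gamma$.
\end{thmC}

The Poisson relation says that the positive singularities of $\Tr U(t)$ lie at lengths of closed geodesics. Whether some length can fail to be a singularity is a long-standing question; see [Z.3] and [KV].

\begin{thmD}
Let $M$ be any closed manifold.

\noindent (i) Let $\dim M\ge2$ and $L>0$. Every metric on $M$ is a $C^0$ limit of smooth metrics with the following property. Up to orientation there are exactly two closed geodesics of length $L$, both simple and non-degenerate, and $\Tr U(t)$ is $C^\infty$ near $t=L$.

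\noindent (ii) Let $\dim M\ge4$ and $T>1$. There is a smooth metric on $M$ whose shortest closed geodesic has length $1$, and for which $\Tr U(t)$ is $C^\infty$ on $0<|t|<T$.
\end{thmD}

The closest earlier result is that of Koval and Vig [KV]. They use orbits with opposite Maslov phases to make the wave trace of a convex plane domain $C^N$ near a length, for any finite $N$. Work in progress of Hezari and Zelditch on infinite order cancellation between bouncing ball orbits is reported in [KKV]. We use the same cancellation mechanism, and know of no earlier example for the Laplacian on functions on a closed manifold. In the other direction, Li, Wu and Zhou [LWZ] prove in dimension three that the shortest length is a singularity if it is smaller than the conjugate radius.

We do not settle (ii) in dimensions $2$ and $3$. The metric in (ii) depends on $T$, so Colin de Verdi\`ere's question whether $\Tr U(t)$ can be smooth on all of $\R\setminus\{0\}$ (see [KV]) remains open.

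The proof of Theorems A and B has two steps. We first express $w$ through a monodromy operator. This reduction is due to Marvizi--Melrose, Popov [P] and Sj\"ostrand--Zworski [SZ], and Popov used it to study degenerate orbits by oscillatory integrals. We include a proof because we need the complete symbol. We then dilate the normal variables. This turns the coefficients we want into derivatives at a quadratic Hamiltonian, where they are computed by the Schwinger--Dyson argument, with collective coordinates for the zero modes. Formal expansions in a periodic Green's function, for Schr\"odinger operators, are due to Gaspard--Alonso [GA] and Gr\'emaud [Gr]. Rigorous diagram expansions for billiards appear in [Z.4] and [KKV].

The sections are as follows.

\S1: The model

\S2: Reduction to the monodromy operator

\S3: Dilation and Wick's rule: Proof of Theorem B

\S4: Local formulae and their optimality: Proof of Theorem A

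\S5: Prescribing the invariants: Proof of Theorem C

\S6: Silent lengths: Proof of Theorem D

\S7: Explicit formula in dimension 2

\section{The model}

\noindent{\bf \S1.1: Coordinates.} A parallel orthonormal normal frame along $\gamma$ gives Fermi coordinates $(s,y)\in\R\times\R^n$; we put $y_0=s$. The normal bundle $X$ of the primitive geodesic is the quotient of $\R\times\R^n$ which identifies the slices at $s$ and $s+L^\#$ by the holonomy. Periodicity always refers to this identification. Near the zero section, $X$ carries the pulled back metric, and
\begin{equation}\label{fermi}
g^{00}=1+K(s)y\cdot y+O(|y|^3),\quad g^{0j}=O(|y|^2),\quad g^{ij}=\delta^{ij}+O(|y|^2)
\end{equation}
for $1\le i,j\le n$. Only (\ref{fermi}) is used below. The same coordinates therefore serve for every metric with the same $2$-jet along $\gamma$. On half-densities, with $J=(\det g_{ab})^{1/2}$,
\[
\Delta=-\sum_{a,b=0}^n\partial_{y_a}g^{ab}\partial_{y_b}+q,\qquad q=J^{-1/2}\sum_{a,b=0}^n\partial_{y_a}\big(g^{ab}\partial_{y_b}J^{1/2}\big).
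\]

\noindent{\bf \S1.2: The polynomials $V_j$.} Put $y=\ep x$ and expand all coefficients as formal series in $\ep$. Write $\partial_j=\partial_{x_j}$, use a dot for $\partial_s$, and sum over repeated indices $i,j\ge1$. With $D=g^{0j}\partial_j+\partial_jg^{0j}$, direct calculation gives
\[
\ep^2e^{s/\ep^2}(\Delta+\ep^{-4})e^{-s/\ep^2}=-\ep^2g^{00}\partial_s^2+2B\partial_s+2C,
\]
where
\begin{align*}
B&=g^{00}-\tfrac12\ep D-\tfrac12\ep^2\dot g^{00},\\
2C&=\ep^{-2}(1-g^{00})-\partial_ig^{ij}\partial_j+\ep^{-1}D+\dot g^{00}-\ep\dot g^{0j}\partial_j+\ep^2q .
\end{align*}
This operator has the right factor $\partial_s+H$, with $H$ an operator in $x$, exactly when
\begin{equation}\label{ric}
H=C+(1-B)H-\tfrac12\ep^2g^{00}(H^2-\dot H).
\end{equation}
Since $B=1+O(\ep^2)$, this equation determines $H=\sum_{j\ge0}\ep^jH_j(s)$ recursively, and
\[
H_0=-\tfrac12\big(\partial_j\partial_j+K(s)x\cdot x\big).
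\]
Write $H_j(s)$ as a symmetrically (Weyl) ordered polynomial in $x$ and $\partial_x$. We define $V_j(s)$ by substituting $x(s)$ for $x$ and $-\dot x(s)$ for $\partial_x$ in this polynomial.

\begin{lem}\label{deg}
$H_j$ has degree at most $j+2$ in $(x,\partial_x)$. Its coefficients are universal rational polynomials in the $\partial^\mu g_{ab}(s,0)$, and each monomial contains at most $j+2$ derivatives in total.
\end{lem}

\begin{proof}
For the coefficient of $\ep^j$ in $C$, the degree and the number of derivatives are both at most $j+2$. For the coefficient of $\ep^j$ in $B$ or $g^{00}$, both are at most $j$. Now use induction in (\ref{ric}).
\end{proof}

\noindent{\bf \S1.3: The Green's kernel.} Let $Y_1,\dots,Y_{2n}$ be a basis of the normal Jacobi fields. Let $Y^a$ be the dual basis for the Wronskian, so that $Y^a\cdot\dot Y_b-\dot Y^a\cdot Y_b=\delta_{ab}$.

\begin{lem}\label{green}
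If $\gamma$ is non-degenerate, then for $0\le s,s'\le L$
\[
G(s,s')=\sum_a\big((\mathbf 1_{s<s'}-\beta)Y_a\big)(s)\otimes Y^a(s').
\]
If $G(s,s)=0$, then every normal Jacobi field that vanishes at $s$ also vanishes at $s+L$.
\end{lem}

\begin{proof}
For $e\in\R^n$, the Jacobi field $Y=\sum_a(Y^a(s')\cdot e)Y_a$ has $Y(s')=0$ and $\dot Y(s')=e$. Consider the field equal to $(I-\beta)Y$ for $s<s'$ and to $-\beta Y$ for $s>s'$. It is continuous, and its derivative jumps by $-e$ at $s'$. It is periodic because $-P_\gamma\beta=I-\beta$. Hence it equals $G(\cdot,s')e$.

If $G(s,s)=0$, the restrictions of the fields $G(\cdot,s)e$ to $[s,s+L]$ form an $n$-dimensional space of Jacobi fields vanishing at both ends. This is the whole space of those vanishing at $s$.
\end{proof}

In the elliptic case of [Z.1] one takes a basis of eigenfields. Then $\beta$ is diagonal, with entries the Floquet invariants $\beta_j=(1-e^{i\alpha_j})^{-1}$ and $1-\beta_j$.

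\section{Reduction to the monodromy operator}

Let $\gamma$ be isolated, and put $h=1/\lambda$ and $Q=\sqrt\Delta$. We use the semi-classical calculus [Zw]. Let $(\xi_0,\eta)$ be dual to $(s,y)$, and let $\gamma$ also denote the orbit $\{y=\eta=0,\ \xi_0=1\}$. The sign $\equiv$ means equality modulo $O(h^\infty)$, microlocally near $\gamma$ in the case of operators.

Neighborhoods of this orbit in $T^*M$ and $T^*X$ are identified, even if the geodesic crosses itself. For bounded times, the propagator near the orbit depends only on the complete symbol of $Q$ there. We may therefore work on $X$ or on its cover. A periodic family of $h$-pseudodifferential operators in $y$, with parameter $s$, will be called {\it tangential}.

\begin{lem}\label{fact}
There are a tangential operator $\Lambda$, with real principal symbol, and an $h$-pseudodifferential operator $E$, elliptic near $\gamma$, such that
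\[
i(Q-\lambda)\equiv EF,\qquad F=\partial_s-i\lambda\Lambda .
\]
The Taylor series of $\Lambda$ at $y=\eta=h=0$ is $1+\ep^2H$, under the substitution
\begin{equation}\label{sub}
ih=\ep^2,\qquad y=\ep x,\qquad hD_y=-\ep\partial_x .
\end{equation}
\end{lem}

\begin{proof}
Write $h^2\Delta-1=g^{00}(hD_s)^2+B_1hD_s+B_2$ with $B_1,B_2$ tangential. We solve
\[
g^{00}\big(\Lambda^2+h(D_s\Lambda)\big)+B_1\Lambda+B_2\equiv0 .
\]
For the principal symbol we take the root near $1$ of the corresponding quadratic equation. By (\ref{fermi}) it is $1-\frac12(|\eta|^2+Ky\cdot y)+O(|(y,\eta)|^3)$. The root is simple, so the lower order symbols are determined recursively. Borel's lemma sums them to a symbol that is smooth in $h\ge0$. Then
\[
h^2\Delta-1\equiv E_0(hD_s-\Lambda),\qquad E_0=g^{00}(hD_s+\Lambda)+B_1 ,
\]
and we take $E=(hQ+1)^{-1}E_0$.

Under (\ref{sub}) we have $\lambda^2=-\ep^{-4}$ and $F=\partial_s+\ep^{-2}\Lambda$. The Taylor series of $\ep^{-2}(\Lambda-1)$ is a power series in $\ep$ with polynomial coefficients. It solves (\ref{ric}), so it equals $H$.
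\end{proof}

Cut off the symbol of $\Lambda-1$ to a neighborhood of $y=\eta=0$ by an $O(n)$-invariant function. Let $\M(s,s')$ be the solution operator of $Ff=0$ from the slice $s'$ to the slice $s$. Near $y=\eta=0$ it is a Fourier integral operator quantizing the geodesic flow between these slices. Let $\chi$ be the quantization of an $O(n)$-invariant cutoff in $(y,\eta)$ with small support, equal to $1$ near $0$. Put
\[
Z(\lambda)=\Tr\,\M(L,0)\chi .
\]

We shall repeatedly use the following consequence of non-stationary phase. A compactly microlocalized Fourier integral operator whose wave front relation misses the diagonal has trace $O(h^\infty)$. Since $\gamma$ is isolated, the only diagonal points below lie over $\gamma$. So the cutoffs may be changed away from $\gamma$, and commuted with other factors inside a trace.

\begin{prop}\label{mono}
$w(\lambda)\equiv\frac1{im}\,\partial_\lambda Z(\lambda)$.
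\end{prop}

\begin{proof}
The operator $F$ generates the group $(e^{-tF}f)(s)=\M(s,s-t)f(s-t)$. Put
\[
W=\int\rho(t)e^{it(\lambda-Q)}dt,\qquad W_F=\int\rho(t)e^{-tF}dt .
\]
We claim that $WE\equiv W_F$ near the diagonal over $\gamma$. Work on the cover, and let $f$ be microlocalized near the point $s_0$ of $\gamma$. Take $\rho_0\in C_c^\infty(\R)$ equal to $1$ on $[0,L+2]$, and set
\[
f_1=\int_0^\infty\rho_0(t)e^{it(\lambda-Q)}Ef\,dt,\qquad f_2=\int_0^\infty\rho_0(t)e^{-tF}f\,dt .
\]
Integration by parts in $t$ and Lemma \ref{fact} give $Ff_1\equiv f\equiv Ff_2$ along the part $s<s_0+L+1$ of $\gamma$. Both $f_1$ and $f_2$ are negligible along the part $s<s_0-1$. By propagation of singularities, $f_1\equiv f_2$ near the point $s_0+L$, uniformly for $\|f\|\le1$. Only times near $L$ contribute there, so $\rho_0$ may be replaced by $\rho$. This proves the claim, and hence $w\equiv\Tr\Psi W_FE^{-1}$.

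Now differentiate the factorization in $\lambda$, denoting the derivative by a prime. We get $-i\equiv E'F+EF'$, that is,
\[
E^{-1}\equiv iE^{-1}E'F+iF'.
\]
The first term contributes $i\Tr\Psi FW_FE^{-1}E'$. This is negligible, because $FW_F=\int\dot\rho(t)e^{-tF}dt$ and $\dot\rho$ vanishes near $L$.

The operator $F'$ is tangential, and the kernel of $W_F$ at $s=s'$ is $\M(s+L,s)$. Therefore
\[
w\equiv i\int_0^{L^\#}\Tr\,\chi\,\M(s+L,s)F'(s)\,ds .
\]
On the other hand, Duhamel's formula gives $\partial_\lambda\M(L,0)=-\int_0^L\M(L,s)F'(s)\M(s,0)\,ds$. By cyclicity and periodicity,
\[
\partial_\lambda Z\equiv-m\int_0^{L^\#}\Tr\,\chi\,\M(s+L,s)F'(s)\,ds\equiv im\,w.\qedhere
\]
\end{proof}

\section{Dilation and Wick's rule: Proof of Theorem B}

If $d=0$, the variables $\theta,u,v$ of this section are absent.

\smallskip
\noindent{\bf \S3.1: The dilated family.} For $0\le\delta\le1$ and $\theta\in\R^d$, consider the symbol
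\[
\Lambda^{\delta,\theta}=\delta^{-2}(\Lambda-1)(s,\delta y,\delta\eta;\delta^2h)+\sum_a\theta_a\,\nu_a(s)\cdot y,
\]
multiplied by a fixed cutoff in $(y,\eta)$. By Lemma \ref{fact} it is smooth up to $\delta=0$. Where the cutoff equals $1$, its Taylor series in $\delta$ is given, in the notation (\ref{sub}), by
\begin{equation}\label{tay}
-i\lambda\Lambda^{\delta,\theta}\sim H_0-i\lambda\sum_a\theta_a\,\nu_a\cdot y+\sum_{j\ge1}\delta^j\ep^jH_j .
\end{equation}
Let $\M^{\delta,\theta}(s,s')$ be the solution operator of $\partial_s-i\lambda\Lambda^{\delta,\theta}$. With a cutoff $\chi_0$ equal to $1$ near $0$, put
\begin{equation}\label{Zd}
Z^\delta(u)=(2\pi h)^{-d}\int e^{-i\theta\cdot u/h}\,\Tr\big(\M^{\delta,\theta}(L,0)\chi\big)\,\chi_0(\theta)\,d\theta .
\end{equation}
Fourier inversion gives $Z\equiv e^{i\lambda L}\int Z^1(u)\,du$.

Write $\M^{\delta,\theta}(L,0)$ as a product of short time propagators, each given by a generating function. Then (\ref{Zd}) becomes a finite dimensional oscillatory integral. A critical point consists of a value of $\theta$ and an $L$-periodic orbit of the principal symbol of $\Lambda^{\delta,\theta}$ satisfying $\int_0^L\nu_a\cdot y\,ds=u_a$. For $u=0$ there is the critical point $\theta=0$, $y=\eta=0$. The null space of its Hessian consists of the solutions of the linearized conditions
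\[
\ddot y+Ky=\sum_a\theta_a\nu_a,\qquad y\text{ periodic},\qquad y\perp\N .
\]
Pairing with $\nu_a$ gives $\theta=0$, and then $y\in\N\cap\N^\perp=0$. So the critical point is non-degenerate for every $\delta\in[0,1]$.

Choose the supports of $\chi$ and $\chi_0$ so small that, for all $\delta$ and all small $u$, there is just one critical point. Stationary phase with parameters [Ho, Theorem 7.7.6] gives, for small $u$,
\[
Z^\delta(u)=h^{-d/2}e^{iS^\delta(u)/h}A^\delta(u;h).
\]
Here $A^\delta$ is an elliptic classical symbol of order $0$, and $S^\delta$ and $A^\delta$ are smooth in $(\delta,u)$. The phase and the expansion of the symbol do not depend on the cutoffs. We have $S^\delta(0)=0$ and $\nabla S^\delta=-\theta(u)$. The linearized problem for given $u$ has the solution $y=\sum u_a\nu_a$, $\theta=0$, so $S^\delta=O(|u|^3)$.

Put $S=S^1$, and write $A^1\sim c_\gamma\sum A_l(u)(ih)^l$ with $A_0(0)=1$. In $\int Z^1(u)\,du$, stationarity in $u$ forces $\theta=0$. Since $\gamma$ is isolated, it then forces $u=0$. We may therefore insert a cutoff near $u=0$, and Proposition \ref{mono} gives the first formula of Theorem B. The remainders may be differentiated in $\lambda$ by interpolation, since their second derivatives grow at most polynomially.

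For $\delta>0$, the change of variables $(y,\theta,u,h)\mapsto(\delta y,\delta\theta,\delta u,\delta^2h)$ carries the $\delta$-problem to the problem at $\delta=1$, up to cutoffs. Hence $Z^\delta(u;h)\equiv\delta^dZ^1(\delta u;\delta^2h)$. Comparing expansions, and using continuity at $\delta=0$, we find
\begin{equation}\label{scal}
Z^\delta(u)\sim c_\gamma h^{-d/2}\exp\Big(-\frac{S(\delta u)}{\delta^2\ep^2}\Big)\sum_l(\delta\ep)^{2l}A_l(\delta u),\qquad0\le\delta\le1 .
\end{equation}
This expansion may be differentiated in $\delta$.

\smallskip
\noindent{\bf \S3.2: The quadratic Hamiltonian.} Let $\delta=0$. Given polynomials $\Pi_1,\dots,\Pi_r$ in $(x,\partial_x)$ and times $s_1<\dots<s_r$, form the operator
\[
\M^{0,\theta}(L,s_r)\,\Pi_r\,\M^{0,\theta}(s_r,s_{r-1})\cdots\Pi_1\,\M^{0,\theta}(s_1,0).
\]
Let $\Omega(\Pi_1(s_1)\cdots\Pi_r(s_r))$ be the integral (\ref{Zd}) with this operator in place of $\M^{\delta,\theta}(L,0)$. Factors inside $\Omega$ are always understood to be arranged by time. By (\ref{scal}), $\Omega(1)\equiv c_\gamma h^{-d/2}$.

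\begin{lem}\label{wick}
Let $\Pi=\Pi_1(s_1)\cdots\Pi_r(s_r)$ and $v=u/\ep$. Then $\Omega(\Pi)\equiv\la\Pi\ra_v\,\Omega(1)$, uniformly in the times. On the right, each $\Pi_i$ is symmetrically ordered and $(x,\partial_x)$ is read as $(x(s_i),-\dot x(s_i))$.
\end{lem}

\begin{proof}
Suppose first that each $\Pi_i$ is a single $x_k$ or $\partial_{x_k}$. Let $\widehat\Pi_i$ be the product with the $i$th factor omitted, and put $\Xi(s)=\Omega(x(s)\Pi)$. Derivatives of the cutoffs vanish near the critical point. So the following hold modulo $O(h^\infty)$.

(a) Differentiating in the time of a factor replaces that factor by its commutator with (\ref{tay}) at $\delta=0$. We have $[H_0,x]=-\partial_x$ and $[H_0,\partial_x]=Kx$. Hence, away from the $s_i$, $\dot\Xi=-\Omega(\partial_x(s)\Pi)$, and $\ddot\Xi+K\Xi$ is a linear combination of the $\nu_a$ with constant coefficients.

(b) The jumps at $s_i$ are given by the commutation relations. If $\Pi_i=x_k$, then $\Xi$ is continuous and $\dot\Xi$ jumps by $-e_k\Omega(\widehat\Pi_i)$. If $\Pi_i=\partial_{x_k}$, then $\Xi$ jumps by $-e_k\Omega(\widehat\Pi_i)$ and $\dot\Xi$ is continuous.

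(c) By cyclicity of the trace, $\Xi$ and $\dot\Xi$ are periodic.

(d) Duhamel's formula for $\partial_{\theta_a}$ and integration by parts in $\theta_a$ give $\int_0^L\nu_a\cdot\Xi\,ds=v_a\Omega(\Pi)$.

As in \S3.1, this linear boundary value problem has only one solution. Put $G_i(s)=G(s,s_i)e_k$ if $\Pi_i=x_k$, and $G_i(s)=-\partial_{s'}G(s,s_i)e_k$ if $\Pi_i=\partial_{x_k}$. These fields are periodic and orthogonal to $\N$. They solve the Jacobi equation modulo $\N$ away from $s_i$, and they have the jumps required in (b). Thus
\[
\Xi(s)\equiv\sum_av_a\nu_a(s)\,\Omega(\Pi)+\sum_iG_i(s)\,\Omega(\widehat\Pi_i).
\]
This identity and its $s$-derivative are the recursion which defines $\la\cdot\ra_v$. The linear case follows by induction on $r$.

An ordered monomial is obtained by letting several times coalesce in the corresponding order. A symmetric monomial is the average over all orders. In that average the relative orders within disjoint pairs are independent, so each pair at equal times receives the mean of its two one-sided limits.
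\end{proof}

By (\ref{tay}) and Duhamel's formula, the coefficient of $\delta^p$ in the Taylor series of $Z^\delta(u)$ at $\delta=0$ is, modulo $O(h^\infty)$,
\[
\ep^p\sum_r(-1)^r\sum_{j_1+\dots+j_r=p}\int_{s_1<\dots<s_r}\Omega\big(H_{j_1}(s_1)\cdots H_{j_r}(s_r)\big)\,ds .
\]
By Lemma \ref{wick} this is $c_\gamma h^{-d/2}\ep^pz_p(u/\ep)$. Compare it with the coefficient of $\delta^p$ in (\ref{scal}). After division by $c_\gamma h^{-d/2}$, both are polynomials in $u$ and $\ep^{\pm1}$. They agree modulo $O(h^\infty)$ for all small $u$, so they are equal. This is (\ref{gen}), and Theorem B is proved. \qed

\section{Local formulae and their optimality: Proof of Theorem A}

\noindent{\bf \S4.1: The formula and the bounds.} A non-degenerate geodesic is isolated and has $d=0$. Theorem B then gives $A_l=z_{2l}$ and
\[
w(\lambda)\sim c_\gamma L^\#e^{i\lambda L}\Big[1+\sum_{k\ge0}\Big(z_{2k+2}+\frac kLz_{2k}\Big)(i/\lambda)^{k+1}\Big].
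\]
The Fourier transform of (\ref{exp}) gives
\[
\overline{w(\lambda)}\sim-2\pi i\,e^{-i\lambda L}\Big[a_{\gamma,-1}+\sum_{k\ge0}k!\,a_{\gamma k}(-i/\lambda)^{k+1}\Big].
\]
The $z_p$ are real, and the formula for $a_{\gamma k}$ follows.

Consider a term of $z_{2k+2}$ with $r$ factors. Then $r\le2k+2$, and each $j_i\le2k+3-r$. By Lemma \ref{deg} the term involves only $|\mu|\le2k+5-r$, and it contains at most $\frac12\sum(j_i+2)=k+1+r$ pairs. By Lemma \ref{green}, each pair is quadratic in the Jacobi fields and of degree at most one in $\beta$. This proves (i)--(iv), since the terms of $z_{2k}$ obey smaller bounds.

\smallskip
\noindent{\bf \S4.2: Optimality.} On surfaces, a {\it formula of the same kind} for $a_{\gamma k}/a_{\gamma,-1}$ means a finite sum of integrals over simplices $0<s_1<\dots<s_r<L$. The integrands are polynomials, with constant coefficients, in $L^{\pm1}$, in $\beta_1=(1-e^{i\alpha})^{-1}$, and in the values at the $s_i$ of the $\partial^\mu g$, of the normalized eigenfields $Y,\bar Y$ and of their derivatives. Nested indefinite integrals can always be written in this way.

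Equation (\ref{top}) below shows that $a_{\gamma k}$ does depend on the derivatives of order $2k+4$. So (i) is optimal.

For the other bounds, put $p=2k+2$ and consider metrics which near $y=0$ have the form
\[
g=\big(1-\omega^2y^2+2b(s)y^3\big)ds^2+dy^2,\qquad s\in\R/2\pi\Z,\quad\omega>0\text{ irrational}.
\]
Here $\alpha=2\pi\omega$, the eigenfield $Y$ is a constant multiple of $\omega^{-1/2}e^{i\omega s}$, and
\[
H_1=b(s)x^3,\qquad G(s,s')=-\frac{\cos\omega(|s-s'|-\pi)}{2\omega\sin\pi\omega}.
\]
Take $b=t_1b_1+\dots+t_pb_p$, where the $b_i$ are supported in disjoint intervals $I_1<\dots<I_p$ inside $(0,1)$. Each factor $b$ uses at least three derivatives. By Lemma \ref{deg}, $H_j$ has degree at most $(j+2)/3$ in $b$, and this is less than $j$ when $j\ge2$. So only $H_1$ contributes to the coefficient of $t_1\cdots t_p$ in $k!\,a_{\gamma k}/a_{\gamma,-1}$. That coefficient is
\begin{equation}\label{multi}
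\int b_1(s_1)\cdots b_p(s_p)\,\mathcal G(s)\,ds,\qquad\mathcal G(s)=\la x(s_1)^3\cdots x(s_p)^3\ra .
\end{equation}

As $\omega\to1$, $\sin(\pi\omega)G(s,s')\to\frac12\cos(s-s')$, which is positive on $(0,1)^2$. Fix nonzero $b_i\ge0$. Then (\ref{multi}) has exact order $|\beta_1|^{3k+3}$ as $\omega\to1$, while all the other data stay bounded. Hence (iv) is optimal.

A single integration variable cannot carry two different $b_i$, because their supports are disjoint. An integral over fewer than $p$ variables thus has no term in $t_1\cdots t_p$. Hence (iii) is optimal.

Finally, suppose that a formula has degree $N$ in the Jacobi fields, and extract its coefficient of $t_1\cdots t_p$. Integrate out the variables which carry no $b_i$, and remove derivatives from the $b_i$ by parts. The $b_i$ are arbitrary, so on $I_1\times\dots\times I_p$ the kernel $\mathcal G$ is a sum of polynomials in $s$ times exponentials $e^{i\omega\sum l_is_i}$ with $\sum|l_i|\le N$. Now consider
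\[
\exp3i\omega(s_{k+2}+\dots+s_{2k+2}-s_1-\dots-s_{k+1}).
\]
This exponential arises only from the $(3k+3)!$ pairings in which every pair joins an index $\le k+1$ to an index $\ge k+2$. Its coefficient in $\mathcal G$ is
\[
(3k+3)!\,\Big(\frac{-e^{-i\pi\omega}}{4\omega\sin\pi\omega}\Big)^{3k+3}\ne0 .
\]
Thus $N\ge6k+6$, and (ii) is optimal. \qed

\section{Prescribing the invariants: Proof of Theorem C}

By Lemma \ref{green} and the hypothesis, the symmetric matrix $G(s,s)$ is not identically zero. A primitive closed geodesic has only finitely many self-intersections. So we can choose $e\in\R^n$ and an arc of the primitive geodesic, free of self-intersections, on which $G(s,s)e\cdot e\ne0$. Let $\psi\ge0$ be a nonzero smooth function of $s$ supported in this arc.

Let $p=2k+4$, and multiply the metric by $e^{2\phi}$, where $\phi=t\,\psi(s)(e\cdot y)^p+O(|y|^{p+1})$. This leaves (\ref{fermi}), $G$ and $a_{\gamma,-1}$ unchanged. It changes $B$ and $g^{00}$ by $O(\ep^p)$, and it changes $C$ by $\ep^{p-2}t\psi(s)(e\cdot x)^p+O(\ep^{p-1})$. By (\ref{ric}), $H_j$ is unchanged for $j<2k+2$, and $H_{2k+2}$ increases by $t\psi(s)(e\cdot x)^p$.

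Therefore $z_j$ is unchanged for $j<2k+2$. Since $G(s,s)$ is $L^\#$-periodic, $z_{2k+2}$ changes by
\begin{equation}\label{top}
-t\,m\,(2k+3)!!\int\psi(s)\big(G(s,s)e\cdot e\big)^{k+2}ds .
\end{equation}
The integral is not zero.

We can now choose $t_0,t_1,\dots$ successively so that the Taylor series
\[
\phi\sim\psi(s)\sum_{k\ge0}t_k(e\cdot y)^{2k+4}
\]
gives $a_{\gamma k}=c_ka_{\gamma,-1}$ for every $k$. Multiply the $k$th term by a cutoff in $y$ whose support is so small that the product has $C^{2k+3}$ norm at most $2^{-k}\varepsilon$. The sum is then smooth, has the required Taylor series, and has $C^3$ norm at most $2\varepsilon$. \qed

\section{Silent lengths: Proof of Theorem D}

The kernel of $U(t)$ is symmetric, so a geodesic and its reverse have the same wave invariants.

\smallskip
\noindent{\bf \S6.1: One length.} Given a metric $g_0$, choose two disjoint embedded closed curves $\gamma_1,\gamma_2$ of length $L$ inside a coordinate ball. Their normal bundles are trivial, so there are periodic tubular coordinates in which $g_0=ds^2+dy^2$ at $y=0$. In very thin tubes, replace $g_0$ by
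\[
\big(1-\omega_i^2y_1^2+y_2^2+\dots+y_n^2\big)ds^2+dy^2,\qquad\omega_1L=\frac\pi2,\quad\omega_2L=\frac{5\pi}2 ,
\]
interpolating with a cutoff. This change is $C^0$-small.

The two curves are now closed geodesics, with the same value $2(2\cosh L-2)^{n-1}$ of $|\det(I-P)|$. The Morse index of $\gamma_i$ is the number of $l\in\Z$ with $2\pi|l|<\omega_iL$, which is $1$ for $\gamma_1$ and $3$ for $\gamma_2$. Hence $a_{\gamma_1,-1}+a_{\gamma_2,-1}=0$. Since $\sin\omega_iL\ne0$, Theorem C applies to both. We use it to make $a_{\gamma_ik}=0$ for all $k\ge0$. For the resulting metric $g$, the sum $e_{\gamma_1}+e_{\gamma_2}$ is smooth near $L$.

It remains to remove the other closed geodesics of length $L$. Let $\phi\ge0$ be a smooth function which vanishes exactly on $\gamma_1\cup\gamma_2$, and to infinite order there. Put $g_\tau=e^{2\tau\phi}g$ for $0\le\tau\le1$. The wave invariants of $\gamma_1$ and $\gamma_2$ do not depend on $\tau$.

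Fix $N$ so large that $L/N$ is smaller than the injectivity radius of every $g_\tau$. On polygons whose sides are shorter than the injectivity radius, the function
\[
\mathcal E(\tau,x_1,\dots,x_N)=N\sum_{i\in\Z/N}d_{g_\tau}(x_i,x_{i+1})^2
\]
is smooth. A closed $g_\tau$-geodesic of length $L$ gives a critical point of $\mathcal E(\tau,\cdot)$ with value $L^2$. At this point $\partial_\tau\mathcal E>0$, unless the geodesic lies in $\gamma_1\cup\gamma_2$.

The set $\{0<\tau<1,\ \mathcal E=L^2,\ \partial_\tau\mathcal E>0\}$ is a smooth hypersurface. The critical points of the function $\tau$ on it are exactly the points where $d_x\mathcal E=0$. By Sard's theorem, for almost every $\tau$ the only closed geodesics of length $L$ are $\gamma_1$, $\gamma_2$ and their reverses. Taking such a $\tau$ small proves (i).

\smallskip
\noindent{\bf \S6.2: All lengths up to $T$.} Let $n\ge3$ and fix an integer $N\ge T$. We construct a metric whose closed geodesics of length $\le N+1$ are the iterates of $2N$ circles, and then cancel their contributions one length at a time.

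\smallskip
{\it Step 1: A Morse function.} Let $\mathbb H=\{y=(r,y'):r>0,\ y'\in\R^{n-1}\}$. We need a positive function $\Phi$ on $\mathbb H$, equal to $r$ outside a compact set $\mathcal C\subset\mathbb H$, with the following property. Its critical points with value $\le N+1$ are exactly $2N$ non-degenerate points $p_j^\iota$, where $1\le j\le N$ and $\iota\in\{0,2\}$. The point $p_j^\iota$ has index $\iota$ and value $j$.

By [Mi, Lemma 8.2], for $0\le\iota<n$ there is a function $\Phi_0$ on $\R^n$, equal to $r$ outside a compact set, with exactly two critical points. They are non-degenerate, of indices $\iota$ and $\iota+1$, with values $c_1<c_2$. After translating in $r$ and adding a constant, we may assume that the compact set lies in $\mathbb H$ and that $\Phi_0>0$ on $\mathbb H$.

Choose an increasing diffeomorphism $\kappa$ of $(0,\infty)$ with $\kappa(c_1)=j$ and $\kappa(c_2)=N+2$. The function $\kappa(\Phi_0(\kappa^{-1}(r),y'))$ still equals $r$ outside a compact set, and its critical values are $j$ and $N+2$. Placing these $2N$ modifications over disjoint regions of $y'$ gives $\Phi$.

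Composing with diffeomorphisms supported near the points $p_j^\iota$, we can also arrange that
\[
|\det\Hess\Phi(p_j^2)|=1,\qquad\det\Hess\Phi(p_j^0)=\tau_j .
\]
Here the $\tau_j\in[\frac12,2]$ are parameters, and the germ of $\Phi$ at $p^0_j$ depends smoothly on $\tau_j$ alone. All estimates below are uniform in these parameters.

\smallskip
{\it Step 2: The metric.} Let $\mathcal C'\subset\mathbb H$ be a compact neighborhood of $\mathcal C$, and let $R$ be large. Choose $\psi\in C_c^\infty(\mathbb H)$ equal to $\log(2\pi R)$ on $R\mathcal C'$, with $r\partial_r\psi<1$ everywhere. For this, use the product of a cutoff in $y'$ and a slowly varying cutoff in $\log r$. Regard $r$ and $\vartheta\in\R/\Z$ as polar coordinates on $\R^2$, and put
\[
g=dr^2+dy'^2+f^2d\vartheta^2,\qquad f=2\pi R\,e^{-\psi}\,\Phi(y/R).
\]
Near the axis and near infinity $f=2\pi r$. So $g$ is a smooth metric on $\R^{n+1}$, Euclidean outside a compact set. On $R\mathcal C'$ we have $f=\Phi(y/R)$, and outside $R\mathcal C$ we have $\partial_rf>0$.

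Along a unit speed geodesic, $\xi=f^2\dot\vartheta$ is constant. If $\xi=0$, the geodesic is a straight line in a flat hyperplane containing the axis, and it is not closed. If $\xi\neq0$, it avoids the axis and satisfies
\[
\ddot y=\xi^2f^{-3}\nabla f=-\nabla\big(\xi^2/2f^2\big).
\]
Then $\ddot r>0$ outside $R\mathcal C$, so a closed geodesic must meet $R\mathcal C$. If its length is at most $N+1$ and $R$ is large, it stays in $R\mathcal C'$. There $|\xi|\le f$ is bounded and $\Hess(\xi^2/2f^2)=O(R^{-2})$. Integrating by parts over a period and using Wirtinger's inequality, we get
\[
\int|\ddot y|^2=\int\Hess(\xi^2/2f^2)(\dot y,\dot y)\le O(R^{-2})\int|\dot y|^2\le O(R^{-2})\int|\ddot y|^2 .
\]
So for large $R$, $y$ is constant and is a critical point of $f$. The closed geodesics of length $\le N+1$ are therefore iterates of the circles $\gamma_j^\iota$ over the points $Rp_j^\iota$, and of their reverses. The circle $\gamma_j^\iota$ has length $j$.

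To transfer this to $M$, take a metric on $M$ which is flat on some ball, and multiply it by a large constant. We may assume that it has no closed geodesic of length $\le N+1$, and that the flat ball contains the $(N+1)$-neighborhood of the region where $g$ is not Euclidean. Insert $g$ into this ball. A closed geodesic of length $\le N+1$ must meet that region. It then stays in the ball, so it is on our list.

\smallskip
{\it Step 3: The principal invariants.} Along $\gamma_j^\iota$ the holonomy is trivial, and $K=-j^{-1}R^{-2}\Hess\Phi(p_j^\iota)$ is constant. For large $R$, an iterate of length $\ell\le N+1$ is therefore non-degenerate, has Morse index $\iota$, and satisfies
\[
|\det(I-P)|=\ell^{2n}R^{-2n}j^{-n}\,|\det\Hess\Phi(p_j^\iota)|\,\big(1+O(R^{-2})\big).
\]
By (\ref{exp}), the principal invariants at length $\ell$ sum to zero exactly when an equation of the form
\[
\sum_{j\mid\ell}j^{1+n/2}\big(\tau_j^{-1/2}-1\big)=O(R^{-2})
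\]
holds. The right side is continuous and depends only on the $\tau_j$ with $j\mid\ell$. For large $R$, the intermediate value theorem solves these equations successively for $\ell=1,\dots,N$, with $\tau_\ell=1+O(R^{-2})$. Fix $R$ and these $\tau_\ell$.

\smallskip
{\it Step 4: The remaining invariants.} All the Morse indices are even. By Theorem A, all the $a_{\gamma k}$ of all these geodesics are real multiples of $i$. There are no conjugate points along $\gamma_\ell^0$, so Theorem C applies to it. We can thus give its invariants with $k\ge0$ arbitrary values in $i\R$, by a change of metric near that circle alone.

For $\ell=1,\dots,N$ in turn, choose these values so that $\sum_{L_\gamma=\ell}a_{\gamma k}=0$ for all $k\ge0$. The $\ell$th change affects no principal invariant, and no invariant at a length less than $\ell$.

The closed geodesics of length $\le N+1$ are all non-degenerate. By compactness and the implicit function theorem, after a sufficiently $C^3$-small change of metric, each closed geodesic of length $\le N+\frac12$ is the unique continuation of one of them. Our changes keep the circles geodesic, so they create no new closed geodesic of length $\le N+\frac12$.

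The shortest closed geodesic of the final metric has length $1$, and $\Tr U(t)$ is smooth on $0<t<N+\frac12$. Since $\Tr U(-t)=\overline{\Tr U(t)}$, this proves (ii). \qed

\section{Explicit formula in dimension 2}

On a surface $g=J^2ds^2+dy^2$ with $J_{yy}=-KJ$. With $K$ and its derivatives evaluated at $y=0$, this gives
\[
g^{00}=1+Ky^2+\tfrac13K_yy^3+\big(\tfrac23K^2+\tfrac1{12}K_{yy}\big)y^4+O(y^5),\qquad q=-\tfrac12K+O(y).
\]
From (\ref{ric}) we get $H_1=-\frac16K_yx^3$ and
\[
H_2=-\big(\tfrac13K^2+\tfrac1{24}K_{yy}\big)x^4+\tfrac14K_sx^2-\tfrac14K-Kx^2H_0-\tfrac12H_0^2 .
\]
Symmetric ordering yields
\[
V_2=\tfrac1{24}(K^2-K_{yy})x^4+\tfrac14Kx^2\dot x^2-\tfrac18\dot x^4+\tfrac14K_sx^2+Kx\dot x-\tfrac18K .
\]

Put $a=\la x^2\ra=G(s,s)$ and $c=\la\dot x^2\ra$. The Jacobi equation gives $\la x\dot x\ra=\dot a/2$, $\ddot a=2c-2Ka$ and $\dot c=-K\dot a$. Integrating by parts over $[0,L]$, we find
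\[
\int K\dot a=0,\qquad\int K\dot a^2=2\int(c^2-Kac),\qquad\int(c^2-K^2a^2)=\tfrac14\int K_{ss}a^2 .
\]
Hence
\[
-\int\la V_2\ra=\tfrac18\int\big[K+(K_{yy}+\tfrac14K_{ss})a^2\big].
\]
Adding $\frac12\iint\la V_1(s)V_1(s')\ra$, with
\[
\la x(s)^3x(s')^3\ra=9G(s,s)G(s,s')G(s',s')+6G(s,s')^3,
\]
gives $z_2$, and this is (\ref{dim2}).

For $K=-1$ the result is $-L/8$. This agrees with the factor $e^{iL\sqrt{\lambda^2-1/4}}$ in Selberg's trace formula.

\end{document}
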